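\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2cm]{geometry}
\usepackage{algorithm,algpseudocode}
\usepackage[title]{appendix}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}{Problem}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Power-Sum Decomposition: recovering random polynomials\\ up to the spectral threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the problem of recovering $m$ forms of degree $K\ge2$ in $n$ variables from the sum of their $d$'th powers, where $d\ge 3$. For $K=2$ this is the moment problem for mixtures of centered Gaussians with different covariances. We prove that forms with Gaussian coefficients can be recovered in polynomial time, to any accuracy, whenever $m\le n^{Kd/2}/\operatorname{polylog}n$. The algorithm tolerates adversarial errors of inverse-polynomial size. For sums of cubes of quadratics, this raises the number of components from about $n$ to about $n^3$. It answers, for random forms, the questions of Bafna, Hsieh, Kothari and Xu on how many components an efficient algorithm can handle. Any exponent larger than $Kd/2$ would break the conjectured computational threshold for random tensor decomposition. As an application, mixtures of $n^3/\operatorname{polylog}n$ centered Gaussians with random correlations can be learned in polynomial time from their moments of order four and six.
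\end{abstract}

\section{Introduction}
The method of moments often leads to a polynomial that is known to be a sum of powers of unknown polynomials. If the unknown polynomials are linear, finding them is the problem of symmetric tensor decomposition. The next case arises from Gaussian mixtures. If $y$ is drawn from $\sum_t\omega_t\,\mathcal N(0,\Sigma_t)$, then
\begin{equation}\label{eq:moments}
\E\ip{y}{x}^{2j}=(2j-1)!!\sum_t\omega_t\,(x^T\Sigma_tx)^j,
\end{equation}
so the even moments are power sums of quadratic forms. Power sums of forms of higher degree are also a basic model in the reconstruction of arithmetic circuits~\cite{GKS}.

The nonlinear case has a difficulty of its own. The sixth moment in~\eqref{eq:moments} does not reveal the tensor $\sum_t\omega_t\Sigma_t^{\otimes3}$. It reveals only the sum of fifteen rearrangements of it, one for each Wick pairing of six indices. Random matrices $\Sigma_t$ could be recovered from the unsymmetrized tensor for nearly $n^3$ components, whereas the known algorithms for the symmetrized tensor stop near $n$. We show that, up to logarithmic factors, the symmetrization costs nothing.

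\subsection{The setting}
Fix integers $K\ge2$ and $d\ge3$, and a constant $\kappa\ge1$. We consider the forms
\begin{equation}\label{eq:model}
P=\sum_{t=1}^m w_t\,p_t^{\,d},\qquad p_t(x)=\sum_{I\subset[n],\ |I|=K}g_{t,I}\prod_{i\in I}x_i+q_t(x).
\end{equation}
The $g_{t,I}$ are independent standard Gaussians, and the weights $w_t\in[1,\kappa]$ are fixed and unknown. Each $q_t$ is a form of degree $K$ with no squarefree monomial and with coefficients at most $n^\kappa$ in absolute value. It is otherwise arbitrary, and may depend on the $g_{t,I}$. The usual model, in which all coefficients are independent Gaussians, is thus included (outside an event of negligible probability). We write $\|\cdot\|_\infty$ for the largest absolute coefficient of a polynomial.

\begin{prob}[Random power-sum decomposition]\label{prob:main}
Given $m$, $\eta>0$, and a form $\widetilde P$ with $\|\widetilde P-P\|_\infty\le\eta$, estimate $w_1^{1/d}p_1,\ldots,w_m^{1/d}p_m$ up to order, and up to signs if $d$ is even.
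\end{prob}
The error $\widetilde P-P$ may depend on the $p_t$ in any way.

\subsection{Related work}
Ge, Huang and Kakade~\cite{GHK} learned smoothed mixtures of about $\sqrt n$ Gaussians from six moments. Garg, Kayal and Saha~\cite{GKS} decomposed generic power sums with any polynomial number of terms, provided $d$ is very large. Recent worst-case algorithms also need large $d$~\cite{KST}. The best exponents we know for Problem~\ref{prob:main} are those of Bafna, Hsieh, Kothari and Xu~\cite[Theorem 1.3]{BHKX}, who treat $d$ divisible by $3$; they are listed in Section~\ref{sec:results}. Their algorithm also applies to smoothed inputs given exactly, and its stability on such inputs is studied in~\cite{BE}. They ask whether the bound for cubes of quadratics can be raised from $n$ to $n^2$, or whether there is evidence of hardness beyond $n$. They also ask whether an efficient algorithm can reach $m=n^{f(K)d}$ with $f(K)\to\infty$ as $K\to\infty$.

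Generic uniqueness of the decomposition is known far beyond these bounds~\cite{BCMO}, but the proofs give no efficient algorithm. Blomenhofer~\cite{Blo} uses both $\sum_tw_tp_t^2$ and $\sum_tw_tp_t^3$ in a semidefinite program. He proves that it succeeds on an open set of inputs for $m\le n-1$, and gives numerical evidence for $m=\Theta(n^2)$.

For linear forms, random tensors of order three in dimension $M$ can be decomposed up to rank $M^{3/2}/\operatorname{polylog}M$~\cite{MSS,DDLST}. For order $d$, the \emph{spectral threshold} $M^{d/2}$ is believed to be the limit of polynomial time. Wein~\cite{Wein} proved a matching lower bound for low-degree polynomials, and~\cite{Beyond} studies larger ranks in subexponential time.

A similar difficulty arises in the work of Landa and Shkolnisky~\cite{LS} on estimating a low-rank covariance matrix from randomly shifted observations. Their fourth moment is a sum of Wick terms, each a rearrangement of a low-rank matrix, and the linear equations for these terms are underdetermined. They treat each low-rank piece as a separate unknown and fit the sum by least squares over a convex set. This determines every piece up to a scalar. They then find the scalars from a linear system, built from products of the estimate with shifted copies of itself. We carry their view of a moment as a sum of low-rank Wick terms over to power sums, which they do not consider, and our Steps 3 and 4 resemble their procedure.

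Several of our tools come from tensor decomposition. Contracting a tensor with a copy of itself appears in~\cite{GM,HSSS,DDLST}, and a related lifting appears in~\cite{HSS}. Random contraction under spectral constraints is from~\cite{MSS,SS}. Local refinement under a spectral norm constraint is from~\cite{AGJ}. Our matrix norm bound is an instance of those in~\cite{AMP,BLNV}.

\subsection{Our contributions and main results}\label{sec:results}
\subsubsection{Recovery up to the spectral threshold}
\begin{thm}[Polynomial-time recovery]\label{thm:main}
There are a constant $C_0=C_0(K,d,\kappa)$ and a randomized algorithm for Problem~\ref{prob:main} with the following guarantee. Suppose that
\[
m\le n^{Kd/2}/(\log n)^{C_0},\qquad \eta\le n^{-C_0}.
\]
Then the algorithm runs in time polynomial in $n$ and $\log(1/\eta)$. With probability $1-O(1/n)$, its output satisfies, after reordering,
\[
\|\widetilde p_t-\sigma_tw_t^{1/d}p_t\|_\infty\le n^{C_0}\eta\qquad(t=1,\ldots,m),
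\]
where $\sigma_t=\pm1$ and $\sigma_t^d=1$.
\end{thm}
The admissible numbers of components compare as follows, ignoring logarithmic factors.
\begin{center}
\begin{tabular}{lcc}
 & Bafna et al.~\cite{BHKX} & Theorem~\ref{thm:main}\\ \hline
$K=2$, $d=3$ & $n$ & $n^3$\\
$K=2$, $d=6$ & $n^2$ & $n^6$\\
$K\ge2$, $d=9,12,\ldots$ & $n^{2Kd/(3(5K-4))}\le n^{2d/9}$ & $n^{Kd/2}$
\end{tabular}
\end{center}
For random forms, then, the bound for cubes of quadratics can be raised past $n^2$, and any $f(K)<K/2$ is attainable. We make no claim for general smoothed inputs.

\subsubsection{Gaussian mixtures and optimality}
In Section~\ref{sec:consequences} we learn mixtures of $n^d/\operatorname{polylog}n$ centered Gaussians with random correlations and arbitrary variances from moments of order at most $2d$ (Corollary~\ref{cor:mixture}). We also observe that improving the exponent $Kd/2$ would take random tensor decomposition past the spectral threshold (Proposition~\ref{prop:reduction}).

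\section{Multilinear coefficients and their flattenings}\label{sec:coeffs}
We begin by splitting off $\lceil\log n\rceil$ disjoint \emph{blocks} of variables, each of size $\ell=\lfloor n/\lceil\log n\rceil\rfloor$, and we set $N=\ell^K$. For a set $S$ of $O(1)$ blocks, $H_S$ is the space of arrays with one index in each block of $S$. A \emph{bundle} is a set of $K$ blocks. A \emph{grouping} of $S$ is a partition of $S$ into bundles, and $\Pi(S)$ is the set of groupings. For $K=2$, groupings are Wick pairings.

For a bundle $B$, let $a_t^B\in H_B$ have the entries $g_{t,I}/\sqrt N$, where $I$ takes one variable from each block of $B$. These arrays are independent for different pairs $(t,B)$. Define
\[
a_t^\pi=\bigotimes_{B\in\pi}a_t^B,\qquad h_t^S=\sum_{\pi\in\Pi(S)}a_t^\pi,\qquad U_\pi=[\,a_1^\pi,\ldots,a_m^\pi\,].
\]
For the empty grouping, $U_\pi$ is a row of $m$ ones.

\begin{prop}[Explicit form of the data]\label{prop:explicit}
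Let $S$ consist of $Kd$ blocks. Let $T^S\in H_S$ contain the coefficients in $P/(d!\,N^{d/2})$ of the monomials with one variable from each block of $S$. Then
\begin{equation}\label{eq:T}
T^S=\sum_{t=1}^mw_th_t^S=\sum_{\pi\in\Pi(S)}\ \sum_{t=1}^mw_ta_t^\pi.
\end{equation}
\end{prop}
\begin{proof}
A squarefree monomial of $p_t^d$ is a product of $d$ disjoint squarefree monomials of $p_t$, and each such product occurs in $d!$ orders.
\end{proof}
Each grouping contributes to~\eqref{eq:T} a tensor of rank at most $m$ with respect to its own bundles. These contributions have comparable Euclidean norms. They can be told apart by the operator norms of their flattenings, as we now describe.

We write $\|\cdot\|$ for the Euclidean norm of an array, and $u=v+O(\delta)$ for $\|u-v\|=O(\delta)$. For $X\in H_{R\cup C}$ with $R,C$ disjoint, $\|X\|_{R|C}$ is the operator norm of $X$ as a matrix with rows $H_R$ and columns $H_C$. Contraction of $X$ with $u\in H_R$ is denoted $X(u)\in H_C$. Implicit constants depend only on $K,d,\kappa$, and $X\lesssim Y$ means $X\le(\log n)^{O(1)}Y$. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $n^{-\omega(1)}$. We freely intersect polynomially many such events.

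Let $\lambda=(\log n)^c$, where the constant $c$ exceeds every exponent hidden in $\lesssim$ below. We use three parameters:
\[
\eps=\lambda\Big(\ell^{-1/2}+\Big(\frac{m}{N^{d/2}}\Big)^{1/2}\Big),\qquad
\rho=\lambda\Big(\frac1N+\frac{m}{N^{d-1}}\Big)^{1/2},\qquad
\Lambda=\lambda\Big(1+\frac mN\Big)^{1/2}.
\]
The constant $C_0$ is chosen last. Since $m/N^{d/2}=O((\log n)^{Kd/2-C_0})$, a large $C_0$ gives $\rho\le\eps=o(1)$ and
\begin{equation}\label{eq:small}
\lambda\rho^{\,j}\Big(1+\frac{m}{N^{d-1-j}}\Big)^{1/2}=o(1)\qquad(1\le j\le d-2).
\end{equation}
Indeed, for $d=3$ the left side is $\lambda^2(N^{-1/2}+m/N^{3/2})$. For $d\ge4$ we have $m/N^{d-1}\le1/N$, and the left side is $O(\lambda^dN^{-1/2})$.

\begin{lem}[Geometry of the groupings]\label{lem:geometry}
The following hold w.o.p.
\begin{enumerate}
\item[(a)] For every bundle $B$ and all $s\ne t$, both $\big|\|a_t^B\|-1\big|$ and $|\ip{a_s^B}{a_t^B}|$ are $\lesssim N^{-1/2}$. Also, $\|a_t^B\|_{B'|B\setminus B'}\lesssim\ell^{-1/2}$ whenever $\emptyset\ne B'\subsetneq B$.
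\item[(b)] If $\pi,\pi'\in\Pi(S)$ have $j$ bundles each, then $\|U_\pi\|_{\op}^2\lesssim1+m/N^j$. If $j\ge d/2$, then $\|U_\pi^TU_{\pi'}-1_{\pi=\pi'}I\|_{\op}\le\eps$.
\item[(c)] Fix numbers $\theta_t=O(1)$. Let $R,C$ be disjoint sets of at least $Kd/2$ blocks each, and let $\pi\in\Pi(R\cup C)$. Then $\|\sum_t\theta_ta_t^\pi\|_{R|C}$ is at most $\eps$ if a bundle of $\pi$ meets both $R$ and $C$, and is $O(1)$ otherwise.
\end{enumerate}
\end{lem}
The proof is in Appendix~\ref{app:geometry}.

The tensors $T^S$ have too few indices for us to extract components directly. We obtain larger tensors by multiplying two of them. If $X\in H_{Z\cup S}$ and $X'\in H_{Z\cup S'}$ with $Z,S,S'$ disjoint, let $X\circ_ZX'\in H_{S\cup S'}$ be their contraction over the blocks of $Z$.

\begin{lem}[Products of two groupings]\label{lem:product}
Let $e=d$, or let $e=4$ and $d=3$. Put $k=\lfloor e/2\rfloor$, and take disjoint sets of blocks with
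\[
|Z|=K,\qquad |R_1|=|C_2|=kK,\qquad |C_1|=|R_2|=(e-1-k)K.
\]
Put $R=R_1\cup R_2$ and $C=C_1\cup C_2$. Call $\pi_1\in\Pi(Z\cup R_1\cup C_1)$ and $\pi_2\in\Pi(Z\cup R_2\cup C_2)$ \emph{aligned} if both contain $Z$ and each of their other bundles lies inside one of $R_1,C_1,R_2,C_2$. For fixed $\theta_t=O(1)$ and any such pair $\pi_1,\pi_2$, aligned or not, w.o.p.
\[
\Big\|\Big(\sum_s\theta_sa_s^{\pi_1}\Big)\circ_Z\Big(\sum_t\theta_ta_t^{\pi_2}\Big)-1_{\mathrm{aligned}}\sum_t\theta_t^2\,a_t^{(\pi_1\cup\pi_2)\setminus\{Z\}}\Big\|_{R|C}=O(\eps).
\]
\end{lem}
The proof is in Appendix~\ref{app:product}.

\section{Recovering the components}\label{sec:recovery}
The algorithm has four steps. Steps 1 and 2 find approximations to the arrays $a_t^B$ on one set of $Kd$ blocks. Step 3 uses them to separate the terms of~\eqref{eq:T}, each array being recovered up to a scalar. Step 4 finds the remaining coefficients and the scalars. We use singular value decompositions and convex programs with operator norm constraints. Both can be computed to accuracy $\delta$ in time polynomial in $n$ and $\log(1/\delta)$, and we omit these numerical errors.

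Step 2 relies on independence between blocks, which an adversarial error could destroy. In Steps 1 and 2 we therefore replace each input coefficient $z$ by
\[
n^{-C_0/2}\lfloor n^{C_0/2}z+\tau\rfloor,
\]
with one uniformly random $\tau\in[0,1)$. The rounded versions of $\widetilde P$ and $P$ differ with probability at most $n^{Kd+C_0/2}\eta\le1/n$. We may thus analyze these two steps as if they were given the rounded $P$. Then the data on a set $S$ depend only on $\tau$ and on the arrays $a_t^B$ with $B\subset S$. Rounding changes the products and contractions of the data below by $n^{O(1)-C_0/2}\le N^{-1}$. This is absorbed in the terms $O(\eps)$ and $O(\rho)$, and we leave it out of the notation.

\subsection{Step 1: Detecting the components}\label{sec:step1}
Choose $Z,R_1,C_1,R_2,C_2$ as in Lemma~\ref{lem:product} with $e=\max(d,4)$. Fix a bundle $Q\subset R_2$ and put $R'=R\setminus Q$. If $d\ge4$, define
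\[
G=T^{Z\cup R_1\cup C_1}\circ_ZT^{Z\cup R_2\cup C_2},\qquad S=C.
\]
If $d=3$, we multiply twice. Take a further bundle $Z'$, and split $R_1=R_1^1\cup R_1^2$ and $C_2=C_2^1\cup C_2^2$ into bundles. Define
\[
F(B_1,B_2|B_3,B_4)=T^{Z'\cup B_1\cup B_3}\circ_{Z'}T^{Z'\cup B_2\cup B_4},
\]
\[
G=F(R_1^1,R_1^2|C_1,Z)\circ_ZF(R_2,Z|C_2^1,C_2^2),\qquad S=R'.
\]
In both cases $G\in H_{R\cup C}$ and $|S|=(d-1)K$. Algorithm~\ref{alg:detect} extracts one vector of $H_S$ for each component. In it, $\Gamma$ and $\Gamma_1$ are large constants, and $X(q)$ is viewed as a matrix with rows $H_{R'}$ and columns $H_C$.

\begin{algorithm}[ht]
\caption{Detecting the components}\label{alg:detect}
\begin{algorithmic}[1]
\State Find $X\in H_{R\cup C}$ with $\|X-G\|_{R|C}\le2\Gamma\eps$ and $\|X\|_{R'|Q\cup C}\le2\Gamma$.
\For{$n^{\Gamma_1}$ independent trials}
\State Draw a standard Gaussian $\zeta\in H_Q$. Let $(y,z)$ be a top singular pair of $X(\zeta)$.
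\State Let $q\in H_Q$ be $X(y\otimes z)$ scaled to unit norm. Let $s_1\ge s_2$ be the top singular values of $X(q)$.
\State If $s_1\ge1/2$ and $s_2\le s_1/2$, record the top singular vector of $X(q)$ on the side $H_S$.
\EndFor
\State Output a maximal set of recorded vectors with pairwise inner products in $(-1/2,1/2)$.
\end{algorithmic}
\end{algorithm}

For a unit vector $u\in H_S$ and a label $s$, define
\[
c_t(u)=w_t\ip{h_t^S}{u},\qquad \delta_s(u)=\Big(\sum_{t\ne s}c_t(u)^2\Big)^{1/2}.
\]

\begin{prop}[Detection]\label{prop:detect}
W.o.p., Algorithm~\ref{alg:detect} outputs exactly $m$ unit vectors. They can be labeled $u_1,\ldots,u_m$ so that $|c_s(u_s)|\ge1/2$ and $\delta_s(u_s)=O(\eps)$ for every $s$.
\end{prop}
The proof is in Appendix~\ref{app:detect}.

\subsection{Step 2: Refining the estimates on unused blocks}\label{sec:step2}
Near the threshold, $\eps$ is only an inverse power of $\log n$, and Step 3 needs the smaller error $\rho$. We perform the following round $\lceil\log_2\log_2N\rceil+2$ times. Choose disjoint bundles $B_1,\ldots,B_{d-1}$ of blocks not used before, and update
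\begin{equation}\label{eq:round}
v_s^i=\frac{T^{S\cup B_i}(u_s)}{\|T^{S\cup B_i}(u_s)\|},\qquad u_s\leftarrow v_s^1\otimes\cdots\otimes v_s^{d-1},\qquad S\leftarrow B_1\cup\cdots\cup B_{d-1}.
\end{equation}
Then choose a set $\Omega$ of $Kd$ unused blocks. For every bundle $B\subset\Omega$, put
\[
\hat b_s^B=T^{S\cup B}(u_s)\big/\|T^{S\cup B}(u_s)\|^{1-1/d}.
\]
In total we use $O(\log\log n)$ blocks, so there are enough of them for large $n$.

\begin{prop}[Refinement]\label{prop:refine}
W.o.p.\ there are signs $\sigma_t$ with $\sigma_t^d=1$ such that, for all $t$ and all bundles $B\subset\Omega$,
\[
\hat b_t^B=\sigma_tw_t^{1/d}a_t^B+O(\rho).
\]
\end{prop}
The proof is in Appendix~\ref{app:refine}.

\subsection{Step 3: Separating the groupings}\label{sec:step3}
In a step resembling one in~\cite{LS}, we now give each low-rank term in~\eqref{eq:T} its own unknowns. Let $b=(b_{t,\pi}^B)$, where $t\in[m]$, $\pi\in\Pi(\Omega)$, $B\in\pi$ and $b_{t,\pi}^B\in H_B$. Define
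\[
\Phi(b)=\sum_{t,\pi}\ \bigotimes_{B\in\pi}b_{t,\pi}^B.
\]
Single out one bundle $B_\pi$ in each $\pi$. For a large constant $\Gamma_2$, let $\mathcal K$ be the convex set of all $b$ such that
\begin{equation}\label{eq:K}
\|b_{t,\pi}^B-\hat b_t^B\|\le\Gamma_2\rho,\qquad
\big\|[\,b_{1,\pi}^B,\ldots,b_{m,\pi}^B\,]\big\|_{\op}\le\Lambda,\qquad
\ip{b_{t,\pi}^B-\hat b_t^B}{\hat b_t^B}=0\ \text{ if }B\ne B_\pi.
\end{equation}
The last condition removes the freedom to rescale the factors of a product.

The set $\mathcal K$ contains an exact solution. Start from the arrays $\sigma_tw_t^{1/d}a_t^B$. For each $(t,\pi)$, rescale those with $B\ne B_\pi$ so that the last condition holds, and rescale the one with $B=B_\pi$ so that the product is unchanged. All scaling factors are $1+O(\rho)$ by Proposition~\ref{prop:refine}. The result $b^\star$ satisfies
\begin{equation}\label{eq:bstar}
b_{t,\pi}^{\star B}=r_{t,\pi}^Ba_t^B,\qquad r_{t,\pi}^B=\sigma_tw_t^{1/d}(1+O(\rho)),\qquad\prod_{B\in\pi}r_{t,\pi}^B=w_t.
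\end{equation}
Hence $\Phi(b^\star)=T^\Omega$, and $b^\star\in\mathcal K$ by Lemma~\ref{lem:geometry}(b).

\begin{lem}[Conditioning of the separation]\label{lem:jacobian}
Let $J=D\Phi(b^\star)$. The following hold w.o.p.
\begin{enumerate}
\item[(a)] $\sup_{b\in\mathcal K}\|D\Phi(b)-J\|_{\op}=o(1)$.
\item[(b)] $\|J\Delta\|\ge0.9\|\Delta\|$ if $\Delta$ is a difference of two points of $\mathcal K$. The same holds if, for each $(t,\pi)$, at most one of the arrays $\Delta_{t,\pi}^B$ is nonzero.
\end{enumerate}
\end{lem}
The proof is in Appendix~\ref{app:jacobian}.

Let $\widetilde T^\Omega$ be computed from the unrounded input, so that $\|\widetilde T^\Omega-T^\Omega\|\le\eta$. Choose any $b^{(0)}\in\mathcal K$, put $\hat J=D\Phi(b^{(0)})$, and solve the convex least-squares problems
\begin{equation}\label{eq:iterate}
b^{(i+1)}=\operatorname*{argmin}_{b\in\mathcal K}\big\|\widetilde T^\Omega-\Phi(b^{(i)})-\hat J(b-b^{(i)})\big\|.
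\end{equation}

\begin{prop}[Separation]\label{prop:separate}
W.o.p., $\|b^{(i)}-b^\star\|=O(\eta)$ after $O(\log(n/\eta))$ iterations.
\end{prop}
\begin{proof}
Integrate $D\Phi-\hat J$ along the segment from $b^{(i)}$ to $b^\star$, which lies in $\mathcal K$. By Lemma~\ref{lem:jacobian}(a), the objective in~\eqref{eq:iterate} is at most $o(1)\|b^{(i)}-b^\star\|+\eta$ at $b=b^\star$. It is no larger at $b^{(i+1)}$. The triangle inequality and both parts of the lemma give
\[
0.8\,\|b^{(i+1)}-b^\star\|\le\|\hat J(b^{(i+1)}-b^\star)\|\le o(1)\|b^{(i)}-b^\star\|+2\eta.
\]
The claim follows because $\mathcal K$ has diameter $n^{O(1)}$.
\end{proof}

\subsection{Step 4: Completing the forms and resolving the scalars}\label{sec:step4}
The rest of the problem is linear. Let $A_t(v_1,\ldots,v_K)=N^{-1/2}\partial_{v_1}\cdots\partial_{v_K}p_t$. Given a vector $v_j\in\mathbb R^n$ for each block $j\in\Omega$, the Leibniz rule gives
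\begin{equation}\label{eq:polar}
\frac{1}{d!\,N^{d/2}}\Big(\prod_{j\in\Omega}\partial_{v_j}\Big)P=\sum_tw_t\sum_{\pi\in\Pi(\Omega)}\prod_{B\in\pi}A_t\big((v_j)_{j\in B}\big).
\end{equation}
If each $v_j$ ranges over the coordinate vectors of block $j$, this is~\eqref{eq:T}. We free $K$ of these arguments, one at a time.

Fix a bundle $B_0\subset\Omega$ and arbitrary indices $i_j\in[n]$ for $j\in B_0$, with repetitions allowed. For $E\subset B_0$, take $v_j$ to be the $i_j$'th coordinate vector when $j\in E$, and let $v_j$ range over block $j$ otherwise. The left side of~\eqref{eq:polar} becomes a known array $T[E]\in H_{\Omega\setminus E}$. For $E\subset B\cap B_0$, the same substitution in $r_{t,\pi}^BA_t((v_j)_{j\in B})$ defines an array $\xi_{t,\pi}^B[E]\in H_{B\setminus E}$. In particular, $\xi[\emptyset]=b^\star$. By~\eqref{eq:bstar}, for nonempty $E$,
\begin{equation}\label{eq:linear}
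\sum_t\ \sum_{\pi,B:\ E\subset B\in\pi}\xi_{t,\pi}^B[E]\otimes\bigotimes_{B'\in\pi\setminus\{B\}}b_{t,\pi}^{\star B'}
=T[E]-\sum_t\ \sum_{\pi\text{ splits }E}\ \bigotimes_{B\in\pi}\xi_{t,\pi}^B[E\cap B].
\end{equation}
Here $\pi$ \emph{splits} $E$ if no bundle of $\pi$ contains $E$. The right side therefore involves only $\xi[E']$ with $E'\subsetneq E$. We solve~\eqref{eq:linear} by least squares in order of increasing $|E|$, for all $n^K$ choices of the indices $i_j$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Outside an event of probability $O(1/n)$, Steps 1--3 give $b^\star$ with error $O(\eta)$. Tensor the left side of~\eqref{eq:linear} with a unit vector of $H_E$. It becomes $J\Delta$, where $\Delta$ has at most one nonzero array for each $(t,\pi)$. By Lemma~\ref{lem:jacobian}(b), the smallest singular value of the system is at least $0.9$. All arrays involved have norm $n^{O(1)}$, and the recursion has depth $K$. Hence every $\xi[E]$ is computed with error $n^{O(1)}\eta$, where the exponent does not depend on $C_0$.

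Fix $\pi_0\in\Pi(\Omega)$ containing $B_0$, and write $r_t=r_{t,\pi_0}^{B_0}$. As the indices $i_j$ vary, the numbers $\xi_{t,\pi_0}^{B_0}[B_0]$ are all the entries of $r_tA_t$. We thus have the whole form $r_tp_t$, and from it the tensor $r_t^da_t^{\pi_0}$. Comparing this with $\bigotimes_{B\in\pi_0}b_{t,\pi_0}^{\star B}=w_ta_t^{\pi_0}$ gives the ratio $w_t/r_t^d=1+O(\rho)$. Multiplying $r_tp_t$ by the positive $d$'th root of the ratio gives $\sigma_tw_t^{1/d}p_t$, with error $n^{O(1)}\eta$. Each step handles arrays of size $n^{O(1)}$ and is repeated at most $n^{O(1)}\log(1/\eta)$ times.
\end{proof}

\section{Gaussian mixtures and optimality of the exponent}\label{sec:consequences}
Let $\Sigma_t=D_t+\gamma W_t$. The $W_t$ are independent symmetric $n\times n$ matrices with zero diagonal and independent standard Gaussian entries above it. The scale $\gamma\in[n^{-\kappa},1]$ is known. The $D_t$ are unknown diagonal matrices with entries in $[0,1]$, and we assume that $\Sigma_t\succeq0$ w.o.p. This holds, for example, if $D_t\succeq I/2$ and $\gamma\le1/(8\sqrt n)$.

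\begin{cor}[Learning the mixture]\label{cor:mixture}
Let $m\le n^d/(\log n)^{C_1}$ for a large constant $C_1=C_1(d,\kappa)$, and let the mixing weights $\omega_t$ be fixed numbers in $[1/(\kappa m),\kappa/m]$. With probability $1-O(1/n)$, all the $\omega_t$ and $\Sigma_t$ can be estimated up to order, within entrywise error $\delta$, from $\operatorname{poly}(n,1/\delta)$ samples of $\sum_t\omega_t\mathcal N(0,\Sigma_t)$ and in polynomial time. Only the empirical moments of orders $2d-2$ and $2d$ are used.
\end{cor}
\begin{proof}
Put $p_t=x^T\Sigma_tx/(2\gamma)$ and $w_t=\kappa m\omega_t$. These follow~\eqref{eq:model} with $K=2$ and with $\kappa^2$ in place of $\kappa$. By~\eqref{eq:moments} and Chebyshev's inequality, $\operatorname{poly}(n,1/\eta)$ samples give $\sum_tw_tp_t^{d}$ and $\sum_tw_tp_t^{d-1}$ within $\eta$. Theorem~\ref{thm:main} yields $f_t=\beta_tp_t$, where $\beta_t=\sigma_tw_t^{1/d}$ and $\beta_t^d=w_t$. Now
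\[
\sum_tw_tp_t^{d-1}=\sum_t\beta_tf_t^{d-1}
\]
is a linear system for the $\beta_t$. Restrict it to the multilinear coefficients on a set $S$ of $2(d-1)$ blocks. Up to a common factor, its columns are then $\beta_t^{d-1}h_t^S$, and it is well conditioned by Lemma~\ref{lem:geometry}(b). This gives $\beta_t$, and hence $w_t$ and $p_t$, with error $n^{O(1)}\eta$. Take $\eta=\delta/n^{O(1)}$.
\end{proof}

\begin{remark}
With equal weights, an unknown matrix $\Sigma_0\succeq0$ with entries bounded by $1$ may be added to all the $\Sigma_t$. Draw an independent copy $W_0$ of $W_1$, and let $\Sigma_*=\frac1m\sum_t\Sigma_t-\gamma W_0/\sqrt m$. The entries of the matrices $\Sigma_t-\Sigma_*$ above the diagonal are independent $\mathcal N(0,\gamma^2)$ variables. The power sums of the corresponding quadratic forms follow from the moments of order at most $2d$ by the binomial theorem, so the same proof applies.
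\end{remark}

\begin{prop}[Reduction from tensor decomposition]\label{prop:reduction}
Let $M=\binom nK$ and $\nu>0$. Suppose that Problem~\ref{prob:main} can be solved in polynomial time for $m=\lceil n^{Kd/2+\nu}\rceil$. Then the tensor $\sum_{t\le m}w_tg_t^{\otimes d}$, with independent standard Gaussian $g_t\in\mathbb R^M$, can be decomposed in polynomial time at this rank, which is at least $M^{d/2+\nu/K}$.
\end{prop}
\begin{proof}
Evaluate the tensor on the vector of squarefree monomials of degree $K$. The result is~\eqref{eq:model} with $q_t=0$, and the coefficients of $p_t$ are the entries of $g_t$. Finally, $M\le n^K$.
\end{proof}
The same argument works for the model in which all coefficients are Gaussian, using all monomials. No polynomial-time algorithm is known for random tensors of such ranks, and low-degree polynomials fail there in a closely related model~\cite{Wein}. The optimality of the exponent $Kd/2$ is conditional on the conjecture that this problem is hard.

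\section{Summary and discussion}
We have shown that sums of $d$'th powers of random forms of degree $K$ can be decomposed in polynomial time for up to $n^{Kd/2}/\operatorname{polylog}n$ components. Up to logarithms, this is the conjectured limit even if the unsymmetrized tensor is given.

Several questions remain. Our proof uses the independence and the zero mean of the squarefree coefficients, and it does not enlarge the range known for small perturbations of arbitrary forms. We have not treated mixtures with different means, or weights of very different sizes. Last, the guarantee is asymptotic and the running time has a large exponent. We have run no numerical experiments, and a practical version would need a faster Step 1.

\begin{appendices}

\section{A bound for products of Gaussian arrays}\label{app:chaos}
Let $\mathcal V$ be a set of $O(1)$ index variables, each with $n^{O(1)}$ values. For $\mathcal W\subset\mathcal V$, let $[\mathcal W]$ be the number of joint values of the variables in $\mathcal W$. Let $\mathcal R,\mathcal C,\mathcal E_1,\ldots,\mathcal E_k$ be $O(1)$ subsets that cover $\mathcal V$. Consider the matrix
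\[
M=\sum_{i}\theta(i)\,g^1[i_{\mathcal E_1}]\cdots g^k[i_{\mathcal E_k}]\;\mathbf e_{i_{\mathcal R}}\mathbf e_{i_{\mathcal C}}^T.
\]
Here $i$ ranges over the joint values of $\mathcal V$, the $g^j$ are independent standard Gaussian arrays, the $\theta(i)=O(1)$ are fixed, and $\mathbf e$ denotes a coordinate vector. Color each array \emph{row} or \emph{column}. Let $\mathcal R'$ be the union of $\mathcal R$ and the $\mathcal E_j$ of the row arrays, and define $\mathcal C'$ likewise. The \emph{cut} of the coloring is $\mathcal R'\cap\mathcal C'$.

\begin{lem}[cf.~\cite{AMP,BLNV}]\label{lem:chaos}
For $p=\log^2n$,
\[
(\E\|M\|_{\op}^p)^{2/p}\lesssim\max_{\mathrm{colorings}}\frac{[\mathcal V]}{[\mathrm{cut}]}.
\]
By Markov's inequality, $\|M\|_{\op}^2$ obeys a bound of the same form w.o.p.
\end{lem}
\begin{proof}
We use the noncommutative Khintchine inequality~\cite[Section 9.8]{Pisier}. For $p\ge2$, fixed matrices $M_j$, and independent standard Gaussians $g_j$, it states that
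\begin{equation}\label{eq:nck}
\Big(\E\Big\|\sum_jg_jM_j\Big\|_{S_p}^p\Big)^{1/p}\le O(\sqrt p)\,\big(\|M_{\mathrm{vert}}\|_{S_p}+\|M_{\mathrm{hor}}\|_{S_p}\big).
\end{equation}
Here $S_p$ is the Schatten norm, and the two matrices on the right stack the $M_j$ vertically and horizontally. Apply this to each array in turn, conditionally on the remaining ones. We obtain one deterministic matrix for each coloring. After zero rows and columns are deleted, its rows and columns are indexed by values of $\mathcal R'$ and $\mathcal C'$. Its entries are $O(1)$, and they vanish unless the row and the column agree on the cut. It is therefore block diagonal, with blocks of $[\mathcal V]/[\mathrm{cut}]$ entries each. This bounds its squared operator norm. In dimension $n^{O(1)}$, the $S_p$ norm is within a constant factor of the operator norm.
\end{proof}

We also apply the lemma to sums $\sum_{s\ne t}M_{st}$, where $M_{st}$ is a product of arrays with label $s$ and arrays with label $t$. For a uniformly random subset $\mathcal L\subset[m]$,
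\[
\sum_{s\ne t}M_{st}=4\,\E_{\mathcal L}\sum_{s\in\mathcal L,\ t\notin\mathcal L}M_{st}.
\]
For fixed $\mathcal L$ the two families of arrays are independent, and the restriction on $(s,t)$ can be put into $\theta$. By the triangle inequality in $L^p$, \emph{in a sum over $s\ne t$ we may treat the $s$-arrays and the $t$-arrays as independent}. In all applications, the variables are the labels, with $m$ values each, and the blocks, with $\ell$ values each. Each array $a^B$ carries the normalization $N^{-1/2}$.

\section{Proof of Lemma~\ref{lem:geometry}}\label{app:geometry}
Part (a) consists of standard bounds for Gaussian vectors and matrices. We record a consequence. Let $\pi\ne\pi'$ be groupings of $S$, and let $X=\bigotimes_{B\in\pi}f^B$ for arbitrary arrays $f^B$. Let $X'$ be $a_t^{\pi'}$ with one factor replaced by an arbitrary array $f'$. Then
\begin{equation}\label{eq:cross}
|\ip{X}{X'}|\lesssim\ell^{-1/2}\|X\|\,\|f'\|.
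\end{equation}
To see this, note that at least two bundles of $\pi'$ are not in $\pi$. Choose one, $B'$, whose factor was not replaced, and choose $B\in\pi$ that meets it. Then $B'\not\subset B$. In the flattening $B|S\setminus B$, the tensor $X$ has rank one, so $|\ip{X}{X'}|\le\|X\|\,\|X'\|_{B|S\setminus B}$. This flattening of $X'$ is a Kronecker product of flattenings of its factors. The factor on $B'$ has operator norm $\lesssim\ell^{-1/2}$ by (a), and we bound the others by their Euclidean norms.

For (b), the diagonal entries of $U_\pi^TU_{\pi'}$ differ from $1_{\pi=\pi'}$ by $\lesssim\ell^{-1/2}$, by (a) and~\eqref{eq:cross}. For the off-diagonal part, use Lemma~\ref{lem:chaos} with $\mathcal V=\{s,t\}\cup S$, $\mathcal R=\{s\}$ and $\mathcal C=\{t\}$. The squared norm is $\lesssim\max m^2/(N^j[\mathrm{cut}])$. If the cut contains a label, then $[\mathrm{cut}]\ge m$. Otherwise all $s$-arrays are rows and all $t$-arrays are columns, so the cut is $S$ and $[\mathrm{cut}]=N^j$. The norm is thus $\lesssim(m/N^j)^{1/2}+m/N^j$, which gives both claims.

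For (c), suppose first that no bundle meets both $R$ and $C$. The matrix is then $U_{\pi_R}\operatorname{diag}(\theta)U_{\pi_C}^T$ for groupings $\pi_R$ of $R$ and $\pi_C$ of $C$, and (b) applies. Otherwise, use Lemma~\ref{lem:chaos} with $\mathcal V=\{t\}\cup R\cup C$. The squared norm is $\lesssim\max m/[\mathrm{cut}]$. If $t$ is not in the cut, all arrays have the same color, so the cut is $R$ or $C$ and $[\mathrm{cut}]\ge N^{d/2}$. If $t$ is in the cut, consider an array whose bundle meets both $R$ and $C$. Whatever its color, it puts a block in the cut, so $[\mathrm{cut}]\ge m\ell$. The norm is at most $\eps$.

\section{Proof of Lemma~\ref{lem:product}}\label{app:product}
We first bound the terms with $s\ne t$. Here $[\mathcal V]=m^2N^{2e-1}$ and there are $2e$ arrays, so the squared norm is $\lesssim\max m^2/(N[\mathrm{cut}])$. A label lies outside the cut exactly when all its arrays have the same color. Note that $k\ge e-1-k\ge e/2-1$. There are three cases.
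\begin{itemize}
\item Both labels are in the cut. The bound is $1/N$.
\item Exactly one label is in the cut. The arrays of the other label put one of $R_1,C_1,R_2,C_2$ in the cut. Hence $[\mathrm{cut}]\ge mN^{e/2-1}$, and the bound is $m/N^{e/2}$.
\item Neither label is in the cut. If the two families have the same color, the cut contains $R$ or $C$. If not, it contains $Z\cup C_1\cup R_2$ or $Z\cup R_1\cup C_2$. In each case $[\mathrm{cut}]\ge N^{e-1}$, and the bound is $m^2/N^e$.
\end{itemize}
Since $e\ge d$, these terms have norm at most $\eps$.

Next, consider the terms with $s=t$. The only bundle that $\pi_1$ and $\pi_2$ can share is $Z$. If they do not share it, all the arrays are independent, and the squared norm is $\lesssim\max m/(N[\mathrm{cut}])$. The cut contains $t$, $R$ or $C$, so this is at most $1/N+m/N^e$.

If they share $Z$, the sum equals $\sum_t\theta_t^2\|a_t^Z\|^2a_t^\pi$, where $\pi=(\pi_1\cup\pi_2)\setminus\{Z\}$. Condition on the arrays $a_t^Z$. If the pair is not aligned, some bundle of $\pi$ meets both $R$ and $C$, and Lemma~\ref{lem:geometry}(c) bounds the norm by $\eps$. If it is aligned, Lemma~\ref{lem:geometry}(a),(b) show that replacing $\|a_t^Z\|^2$ by $1$ changes the matrix by $O(\eps)$.

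\section{Proof of Proposition~\ref{prop:detect}}\label{app:detect}
\paragraph{The structure of $G$.} For $d\ge4$, sum Lemma~\ref{lem:product} over all pairs of groupings. This gives $\|G-Y\|_{R|C}=O(\eps)$, where
\[
Y=\sum_tw_t^2\,h_t^{R_1}\otimes h_t^{R_2}\otimes h_t^{C_1}\otimes h_t^{C_2}.
\]
For $d=3$, the lemma with $e=3$ shows that $F(B_1,B_2|B_3,B_4)$ is within $O(\eps)$ of $\sum_tw_t^2a_t^{\{B_1,B_2,B_3,B_4\}}$ in the flattening $B_1\cup B_2|B_3\cup B_4$. That matrix has norm $O(1)$. If $F_1,F_2$ are the two factors of $G$, viewed as such matrices, then the flattening $R|C$ of $G$ is $(F_1\otimes I_{R_2})(I_{C_1}\otimes F_2)$. Replacing each factor by its approximation therefore costs $O(\eps)$. The lemma with $e=4$ and $\theta_t=w_t^2$ now gives $\|G-Y\|_{R|C}=O(\eps)$, where
\[
Y=\sum_tw_t^4\,a_t^{\{R_1^1,R_1^2,R_2\}}\otimes a_t^{\{C_1,C_2^1,C_2^2\}}.
\]

In both cases $|R'|=(e-2)K\ge Kd/2$. By Lemma~\ref{lem:geometry}(c), the norms $\|Y\|_{R|C}$ and $\|Y\|_{R'|Q\cup C}$ are $O(1)$. So for large $\Gamma$, the tensor $Y$ satisfies the constraints in Algorithm~\ref{alg:detect} with a factor of two to spare. Any feasible $X$ has $\|X-Y\|_{R|C}=O(\eps)$, and its flattenings $R|C$ and $R'|Q\cup C$ both have norm $O(1)$.

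A grouping in $Y$ that does not contain $Q$ has a bundle meeting both $Q$ and $R'$. By Lemma~\ref{lem:geometry}(c), it contributes at most $\eps$ to the flattening $R'|Q\cup C$. The other groupings sum to $\sum_t\theta_t\,a_t^Q\otimes y_t'\otimes z_t'$, where $1\le\theta_t=O(1)$ and
\[
y_t'=|\mathcal A|^{-1/2}\sum_{\pi\in\mathcal A}a_t^\pi,\qquad z_t'=|\mathcal B|^{-1/2}\sum_{\pi\in\mathcal B}a_t^\pi
\]
for fixed nonempty families $\mathcal A\subset\Pi(R')$ and $\mathcal B\subset\Pi(C)$. By Lemma~\ref{lem:geometry}(b) and the polar decomposition, the matrices $[y_t']$ and $[z_t']$ are within $O(\eps)$ in operator norm of matrices with orthonormal columns $y_t$ and $z_t$. Contraction with a unit vector of $H_Q$ gives a matrix whose norm is at most that of either flattening. Consequently,
\begin{equation}\label{eq:diag}
\Big\|X(q)-\sum_t\theta_t\ip{a_t^Q}{q}\,y_tz_t^T\Big\|_{\op}=O(\eps)\qquad\text{for every unit }q\in H_Q.
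\end{equation}

\paragraph{Every recorded vector is correct.} The sum in~\eqref{eq:diag} is a singular value decomposition, up to signs. If a trial is accepted, then by Weyl's inequality the top singular value of this sum is separated from the rest by at least $1/4-O(\eps)$. By Wedin's theorem, the top singular vectors of $X(q)$ are $\pm y_t+O(\eps)$ and $\pm z_t+O(\eps)$ for some $t$.

\paragraph{Every component is recorded.} Fix $s$ and a small constant $\delta_0>0$. Write $\zeta=\alpha\bar a+\zeta'$, where $\bar a=a_s^Q/\|a_s^Q\|$ and $\zeta'\perp\bar a$. The Gaussian variables $\alpha$ and $\zeta'$ are independent. Apply~\eqref{eq:nck} with $p=\log n$. The two stacked matrices are the flattenings $R|C$ and $R'|Q\cup C$ of $X$, composed with a projection. So $\|X(\zeta')\|_{\op}=O(\sqrt{\log n})$ with probability at least $1/2$. By~\eqref{eq:diag} and Lemma~\ref{lem:geometry}(a), $X(\bar a)$ is within $O(\eps)$ of $\theta_sy_sz_s^T$. With probability $n^{-O(1)}$, $\alpha$ exceeds a large multiple of $\sqrt{\log n}$. On the intersection of these events,
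\[
\|X(\zeta)/\alpha-\theta_sy_sz_s^T\|_{\op}\le\delta_0,
\]
and hence $(y,z)=\pm(y_s,z_s)+O(\delta_0)$. By~\eqref{eq:diag} and the Cauchy--Schwarz inequality,
\[
X(y\otimes z)=\sum_t\theta_t\ip{y_t}{y}\ip{z_t}{z}\,a_t^Q+O(\eps)=\theta_sa_s^Q+O(\delta_0).
\]
Thus $q=a_s^Q+O(\delta_0)$. Using~\eqref{eq:diag} once more, $X(q)$ is within $O(\delta_0)$ of $\theta_sy_sz_s^T$. For small $\delta_0$, the trial is accepted and records component $s$. For large $\Gamma_1$, w.o.p.\ this happens for every $s$.

The output therefore has exactly one vector $u_s$ for each $s$. It equals $\pm|\mathcal F|^{-1/2}\sum_{\pi\in\mathcal F}a_s^\pi+O(\eps)$, where $\mathcal F$ is $\mathcal A$ or $\mathcal B$. Since $d-1\ge d/2$, Lemma~\ref{lem:geometry}(b) gives
\[
\big(\ip{h_t^S}{u_s}\big)_t=\sum_{\pi'\in\Pi(S)}U_{\pi'}^Tu_s=\pm|\mathcal F|^{1/2}\,\mathbf e_s+O(\eps),
\]
which proves the proposition.

\section{Proof of Proposition~\ref{prop:refine}}\label{app:refine}
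We use the following consequence of hypercontractivity~\cite[Chapter 6]{Janson}. A vector-valued polynomial $f$ of bounded degree in Gaussian variables satisfies $\|f\|^2\lesssim\E\|f\|^2$ w.o.p.

Fix $s$ and a round. Write $u=u_s$, $c_t=c_t(u)$ and $\delta=\delta_s(u)$, and assume that $|c_s|\ge1/2$ and $\delta=o(1)$. The vector $u$ depends only on the algorithm's random choices and on the arrays inside the blocks used so far. Condition on all of these.

\paragraph{One contraction.} We claim that for a bundle $B$ of unused blocks, w.o.p.
\begin{equation}\label{eq:contract}
T^{S\cup B}(u)=c_sa_s^B+O(\delta+\rho).
\end{equation}
The groupings that contain $B$ contribute $\sum_tc_ta_t^B$. The part with $t\ne s$ is a Gaussian vector with covariance $\delta^2I/N$, so w.o.p.\ its norm is at most $2\delta$. Any other grouping has $j\ge2$ bundles that meet $B$, and their arrays are independent of the conditioning. Its remaining $d-j$ bundles form a grouping $\pi'$ of a subset of $S$. The contribution of this grouping has second moment
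\[
N^{1-j}\sum_tw_t^2\|u(a_t^{\pi'})\|^2\le\kappa^2N^{1-j}\|U_{\pi'}\|_{\op}^2\lesssim N^{1-j}+m/N^{d-1}.
\]
So its norm is at most $\rho$ w.o.p., which proves~\eqref{eq:contract}.

\paragraph{One round.} Let $\sigma$ be the sign of $c_s$. By~\eqref{eq:contract}, the vectors in~\eqref{eq:round} satisfy $v_s^i=\sigma a_s^{B_i}+f^i$, with $\|f^i\|=O(\delta+\rho)$. Let $u'$ and $S'$ be the updated vector and set. Then $c_t(u')=w_t\sum_{\pi\in\Pi(S')}\ip{a_t^\pi}{u'}$.

Consider first a grouping $\pi\ne\{B_1,\ldots,B_{d-1}\}$. It has $j\ge2$ bundles that are not among the $B_i$, and each of them meets at least two of the $B_i$. Their arrays were not used to compute any $v_s^i$, and we condition on all other arrays. Let $\pi'$ consist of the other $d-1-j$ bundles of $\pi$. Then
\[
\E\sum_t\ip{a_t^\pi}{u'}^2=N^{-j}\sum_t\prod_{B_i\in\pi'}\ip{a_t^{B_i}}{v_s^i}^2\le N^{-j}\|U_{\pi'}\|_{\op}^2\lesssim N^{-j}+m/N^{d-1}.
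\]
These groupings therefore change the vector $(c_t(u'))_t$ by $O(\rho)$.

The grouping $\{B_1,\ldots,B_{d-1}\}$ contributes $w_t\prod_i\ip{a_t^{B_i}}{\sigma a_s^{B_i}+f^i}$. For $t=s$, this is $\sigma^{d-1}w_s+O(\delta+\rho)$. For $t\ne s$, expand the product, and consider a term with $j$ factors $f^i$. We bound its Euclidean norm over $t\ne s$. If $j\le d-2$, apply Lemma~\ref{lem:geometry}(a) to the other factors and Lemma~\ref{lem:geometry}(b) to the factors $f^i$. The norm is
\[
\lesssim N^{-(d-1-j)/2}(1+m/N^j)^{1/2}\le(1/N+m/N^{d-1})^{1/2}.
\]
If $j=d-1$, the corresponding matrix $U_\pi$ has norm at most $2$, and the bound is $O((\delta+\rho)^{d-1})$. Altogether,
\begin{equation}\label{eq:recursion}
c_s(u')=\sigma^{d-1}w_s+O(\delta+\rho),\qquad\delta_s(u')=O(\delta^2+\rho).
\end{equation}
The constants are the same in every round, and the assumptions on $u$ hold again for $u'$.

\paragraph{Conclusion.} Initially $\delta=O(\eps)=o(1)$. By~\eqref{eq:recursion}, after $i$ rounds $\delta=O(2^{-2^i}+\rho)$. Hence $\delta=O(\rho)$ before the last round. After it, $\delta=O(\rho)$ and $c_s=\sigma_sw_s+O(\rho)$, where $\sigma_s$ is the $(d-1)$'th power of a sign. Since $d(d-1)$ is even, $\sigma_s^d=1$. Now~\eqref{eq:contract} gives $T^{S\cup B}(u_s)=\sigma_sw_sa_s^B+O(\rho)$ for every bundle $B\subset\Omega$, and the proposition follows by normalization.

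\section{Proof of Lemma~\ref{lem:jacobian}}\label{app:jacobian}
The derivative of $\Phi$ is
\[
D\Phi(b)\Delta=\sum_\pi\sum_{B\in\pi}\sum_t\Delta_{t,\pi}^B\otimes\bigotimes_{B'\in\pi\setminus\{B\}}b_{t,\pi}^{B'}.
\]

\paragraph{Part (a).} Write $b=b^\star+f$. By~\eqref{eq:K}, each array of $f$ has norm $O(\rho)$, and each matrix $[f_{t,\pi}^B]_t$ has operator norm at most $2\Lambda$. Expanding, $(D\Phi(b)-J)\Delta$ is a sum of $O(1)$ sums over $t$. Each has one factor from $\Delta$, $j\ge1$ factors from $f$, and $d-1-j$ factors from $b^\star$. We use the inequality
\[
\Big\|\sum_t\phi_t\otimes\psi_t\Big\|\le\big\|[\psi_t]_t\big\|_{\op}\Big(\sum_t\|\phi_t\|^2\Big)^{1/2}.
\]
If $j\le d-2$, let $\psi_t$ be the product of the factors from $b^\star$. By Lemma~\ref{lem:geometry}(b), the bound is $O(\lambda\rho^j)(1+m/N^{d-1-j})^{1/2}\|\Delta\|$. If $j=d-1$, let $\psi_t$ be one factor from $f$. The bound is then $O(\Lambda\rho^{d-2})\|\Delta\|$. Both are $o(1)\|\Delta\|$ by~\eqref{eq:small}.

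\paragraph{Part (b).} Multiply $\Delta_{t,\pi}^B$ by $\prod_{B'\ne B}r_{t,\pi}^{B'}$, whose absolute value is at least $1-o(1)$. This preserves zero arrays and orthogonality to $\hat b_t^B$. It therefore suffices to prove
\[
\Big\|\sum_{\pi}\sum_{B\in\pi}\sum_t\Delta_{t,\pi}^B\otimes a_t^{\pi\setminus\{B\}}\Big\|^2\ge(1-o(1))\|\Delta\|^2
\]
whenever, for each $(t,\pi)$, all but one of the arrays $\Delta_{t,\pi}^B$ are orthogonal to the corresponding $\hat b_t^B$. Both cases of the lemma have this property. Expand the square over pairs $(s,\pi,B)$ and $(t,\pi',B')$. The identical pairs give $(1+o(1))\|\Delta\|^2$. The other pairs are of three kinds.

If $s=t$ and $\pi\ne\pi'$, then~\eqref{eq:cross} bounds the total by $o(1)\|\Delta\|^2$.

If $s=t$, $\pi=\pi'$ and $B\ne B'$, the inner product is $\ip{\Delta_{t,\pi}^B}{a_t^B}\ip{\Delta_{t,\pi}^{B'}}{a_t^{B'}}$ times a bounded factor. One of the two arrays of $\Delta$ is orthogonal to the corresponding array of $\hat b$. By Proposition~\ref{prop:refine}, the total is $O(\rho)\|\Delta\|^2$.

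For $s\ne t$, fix $(\pi,B)$ and $(\pi',B')$. The sum is a bilinear form in $\Delta$. Its matrix is covered by Lemma~\ref{lem:chaos}, with $\mathcal V=\{s,t\}\cup\Omega$, $\mathcal R=\{s\}\cup B$, $\mathcal C=\{t\}\cup B'$, and $2d-2$ arrays. The squared norm is $\lesssim\max m^2N^{2-d}/[\mathrm{cut}]$. If $s$ is not in the cut, all $s$-arrays are rows, so $\mathcal R'\supset\Omega$ and the cut contains $B'$. Likewise, if $t$ is not in the cut, then $\mathcal C'\supset\Omega$ and the cut contains $B$. Thus $[\mathrm{cut}]$ is at least $m^2$, $mN$ or $N^d$, according as the cut contains two, one or no labels. The squared norm is therefore
\[
\lesssim N^{2-d}+m/N^{d-1}+m^2/N^{2d-2}.
\]
These terms contribute $O(\rho)\|\Delta\|^2$, which completes the proof.

\end{appendices}

\end{document}
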